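\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\integers}{{\mathbb Z}}
\newcommand{\realnos}{{\mathbb R}}
\newcommand{\inter}{{\rm int}\,}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Aspherical homology spheres in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every closed manifold of odd dimension is shown to have the homology of a closed
aspherical manifold, and infinitely many aspherical homology $n$-spheres are constructed
for each $n\geq 3$ with $n\not\equiv 2 \pmod 4$.
\end{abstract}

\section{Introduction}

D. Kan and W. Thurston \cite{KT} proved in 1976 that every connected space has the
homology of a $K(\pi,1)$. The corresponding question for manifolds, in the wording of
C. L\"oh, M. Moraschini, and G. Raptis \cite{LMR}, asks:
\begin{quote}
Is every oriented closed connected $n$-manifold, $n\geq 4$, homology equivalent to an
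oriented closed aspherical manifold?
\end{quote}
The first case to consider is the sphere. Aspherical homology 3-spheres are classical.
J. Ratcliffe and S. Tschantz \cite{RT} solved Problem 4.17 on Kirby's list by constructing
infinitely many aspherical homology 4-spheres. Rational examples were found by
A. Szczepa\'nski \cite{Sz} in odd dimensions and by F. Luo \cite{Luo} in dimension four.
We know of no earlier integral example of dimension greater than four.
In this paper we construct such examples, and we answer the question affirmatively for all odd $n$.

\begin{theorem}\label{spheres}
For each $n\geq 3$ with $n\not\equiv 2\pmod 4$, there are infinitely many homotopy types of
closed smooth aspherical $n$-manifolds that are integral homology $n$-spheres.
\end{theorem}

\begin{theorem}\label{odd}
Let $W$ be a compact PL manifold of odd dimension whose boundary components, if any, are
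aspherical. Then $W$ is homology cobordant, relative to its boundary, to an aspherical
manifold $W'$ whose boundary components are $\pi_1$-injective. Moreover, there is a map
$r:W'\to W$, equal to the identity on the boundary, such that
$$r_*:H_*(W';r^*L)\to H_*(W;L)$$
is an isomorphism for every local coefficient system $L$. If $W$ is smooth, then $W'$ is smoothable.
\end{theorem}

The Hopf-Thurston conjecture predicts that $(-1)^k\chi(M)\geq 0$ for a closed aspherical
$2k$-manifold $M$. Each theorem covers every dimension above two in which this conjecture
allows it to hold. We do not prove the conjecture, and so the case $n\equiv 2\pmod 4$,
$n\geq 6$, of Theorem \ref{spheres} remains open.

In \S 2, we outline the argument and prove three gluing lemmas.
In \S 3, we use the five linked 2-tori of D. Ivan\v{s}i\'c to find a link with aspherical
exterior in a manifold of any dimension.
In \S 4, we prove Theorem \ref{odd} by surgery on this link.
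In \S 5, we prove Theorem \ref{spheres}.
In \S 6, we discuss some properties and limitations of the examples.

\section{Cutting and pasting aspherical manifolds}

In dimension three the method is familiar from the work of R. Myers \cite{Myers83}, \cite{Myers93}.
One chooses a link whose exterior is irreducible with incompressible boundary, and replaces each
solid torus $S^1\times D^2$ around the link by the exterior of a nontrivial knot.
The homology is unchanged, and the result is aspherical.

We follow the same plan. We first find a closed codimension two submanifold $B$ whose
exterior is aspherical with $\pi_1$-injective boundary. We must then replace $B\times D^2$.
When $B$ has odd dimension, it has an open book decomposition. Away from the binding we replace
$D^2$ by a surface of positive genus, twisted around the binding so as to create no new homology.
Near the binding we use induction on the dimension.

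Manifolds are compact and PL, and may be disconnected or empty.
A polyhedron is {\it aspherical} if all its components are.
A subpolyhedron $Y\subset X$ is {\it incompressible} if $X$ and $Y$ are aspherical and each
component of $Y$ is $\pi_1$-injective in $X$. This relation is transitive.
We use Whitehead's theorem on graphs of aspherical spaces \cite{SW} in the following form.
\begin{quote}
(W) If $X_1\cap X_2$ is incompressible in both $X_1$ and $X_2$, then $X_1$ and $X_2$ are
incompressible in $X_1\cup X_2$.
\end{quote}

For manifolds $N$ and $N'$ with the same boundary, write $N\sim N'$ if $N\cup_\partial N'$ is the
boundary of a manifold $Z$ with $H_*(Z,N)=H_*(Z,N')=0$. This is homology cobordism relative to
the boundary. If $N$ is orientable and $H_*(Z,N)=0$, then $Z$ is orientable, and $H_*(Z,N')=0$
follows by duality. The relation $\sim$ is an equivalence relation. It is preserved by taking
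products with a closed manifold, and by gluing another manifold to $N$ and $N'$ along part
of the boundary. We call $N$ {\it realizable} if $N\sim N'$ with $\partial N'$ incompressible in $N'$.

The first lemma is the usual induction in the theory of hyperbolization \cite{DJ}.

\begin{lemma}\label{blocks}
Let $b_1,\ldots,b_m$ be subpolyhedra of a polyhedron, called blocks. Suppose that for each $i$ the set
$\dot b_i=b_i\cap(b_1\cup\cdots\cup b_{i-1})$ is a union of earlier blocks and is
incompressible in $b_i$. If $Y\subset Y'$ are unions of blocks, then $Y$ is incompressible in $Y'$.
\end{lemma}

\begin{proof}
A block $b_j$ that meets $b_i-\dot b_i$ contains $b_i$, by induction on $j$.
Hence $Y'$ is built from $Y$ by adding the missing blocks in order, each $b_i$ being attached
exactly along $\dot b_i$. We induct on the number of blocks in $Y'$.
When $b_i$ is added to a union $Y''$, the induction hypothesis says that $\dot b_i$ is incompressible
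in $Y''$. So $Y''$ is incompressible in $Y''\cup b_i$ by (W).
The case $Y=\emptyset$ shows that $Y'$ is aspherical, which also settles the case $Y=Y'$.
\end{proof}

Write $S^1=\alpha\cup\beta$, where $\alpha$ and $\beta$ are arcs with the same end points.

\begin{lemma}\label{amalgam}
Let $X$ be a polyhedron containing $\Gamma\times\alpha$ and disjoint subpolyhedra $\Phi_0,\Phi_1$,
which meet $\Gamma\times\alpha$ in its two ends $\Gamma_0,\Gamma_1$, respectively.
Suppose that $\Gamma_i$ is incompressible in $\Phi_i$, and $\Phi_i$ in $X$, for $i=0,1$.
Let $E$ be a polyhedron in which $\Gamma\times S^1$ is incompressible. Then $X$, $E$, and
$\Phi=\Phi_0\cup(\Gamma\times\beta)\cup\Phi_1$ are incompressible in $X\cup_{\Gamma\times\alpha}E$.
\end{lemma}

\begin{proof}
By (W), we need only show that an essential loop in $\Phi$ remains essential.
This is clear if the loop is freely homotopic into $\Phi_0$ or $\Phi_1$.
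Otherwise it is freely homotopic to a product $f_1c_1\cdots f_sc_s$, $s\geq 1$, in which $c_j$
crosses $\Gamma\times\beta$ once, and $f_j$ is a path in some $\Phi_i$ that cannot be deformed
within $\Phi_i$ into $\Gamma_i$, keeping its ends fixed.
As $\Phi_i$ is $\pi_1$-injective, $f_j$ cannot be so deformed within $X$ into $\Gamma\times\alpha$.
As $\Gamma\times S^1$ is $\pi_1$-injective, $c_j$ cannot be so deformed within $E$ into
$\Gamma\times\alpha$. Thus the loop is cyclically reduced in the graph of spaces $X\cup E$,
and it is essential by the normal form theorem \cite{SW}.
\end{proof}

We say that a manifold $X$ has {\it incompressible faces with corner} $\Gamma$ if $\partial X$ is
the union of two submanifolds $\Phi_0,\Phi_1$ that meet in their common boundary $\Gamma$,
with $\Gamma$ incompressible in each $\Phi_i$ and each $\Phi_i$ incompressible in $X$.

\begin{lemma}\label{corner}
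Let $X$ have incompressible faces with corner $\Gamma$.

{\rm (a)} Push $\Gamma$ into the interior of $X$ and remove an open neighborhood
$\Gamma\times\inter D^2$ of it. The resulting manifold has incompressible boundary.

{\rm (b)} If $\Gamma\times D^2$ is realizable, then so is $X$.
\end{lemma}

\begin{proof}
Identify a neighborhood of $\Gamma$ in $\partial X$ with $\Gamma\times\alpha$.
Attaching $\Gamma\times D^2$ along $\Gamma\times\alpha$ does not change $X$ up to homeomorphism.
Apply Lemma \ref{amalgam}, taking $E$ to be the product of $\Gamma$ and an annulus in (a),
and taking $E\sim\Gamma\times D^2$ with incompressible boundary in (b).
\end{proof}

\section{Links built from Ivan\v{s}i\'c's linked 2-tori}

A {\it link} in a manifold $F$ is an embedding $B\times D^2\subset F$, with $B$ a manifold of
codimension two, that meets $\partial F$ exactly in $\partial B\times D^2$.
Its {\it exterior} is $X=F-(B\times\inter D^2)$. Put $Y=X\cap\partial F$, so that
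$\partial X=Y\cup(B\times S^1)$. We call the link {\it tight} if $\partial B\times S^1$ is
incompressible in both $Y$ and $B\times S^1$, and $\partial X$ is incompressible in $X$.
In that case $Y$ and $B\times S^1$ are incompressible in $\partial X$ by (W).

\begin{theorem}\label{link}
Every $n$-manifold $W$ with aspherical boundary contains a tight link $B\times D^2$ with $B$ closed,
each component of which lies in an open subset of $W$ that is PL homeomorphic to $\realnos^n$.
\end{theorem}

The proof adapts Gromov's hyperbolization by reflections \cite{Gromov}, \cite{DJ}, and the coning
trick of Davis, Januszkiewicz, and Weinberger \cite{DJW}. The difference is that we drill out a link
and leave the ambient manifold unchanged.

We need two known facts. First, Ivan\v{s}i\'c \cite{I1}, \cite{I2} proved that the standard $S^4$
contains five disjoint 2-tori whose complement is a hyperbolic manifold of finite volume;
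B. Martelli \cite{Martelli} describes them explicitly. Their exterior has incompressible boundary.
Second, by Myers \cite{Myers93}, a proper arc in a compact connected orientable 3-manifold without
boundary spheres is homotopic, with its ends fixed, to an arc whose exterior is irreducible and
has incompressible boundary.

Let $D$ be a disk, let $D_1,D_2$ be disjoint disks in its interior, and put $P=D-\inter(D_1\cup D_2)$.
The 3-sphere $\partial(D\times D^2)$ contains the link
$$(\partial D\times D^2)\cup(D_1\times S^1)\cup(D_2\times S^1),$$
whose exterior is $P\times S^1$.

\begin{lemma}\label{fourball}
This link is the boundary of a tight link in the 4-ball. The latter consists of a punctured torus $G$
bounded by $\partial D$, an annulus joining the other two components, and four tori.
\end{lemma}

\begin{proof}
Let $T\times D^2$ be a tubular neighborhood of one of Ivan\v{s}i\'c's tori. Regard $D$ as a disk in $T$,
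and put $G=T-\inter D$. The closure of $S^4-(D\times D^2)$ is a 4-ball, and it contains the link formed by
$G$ and the other four tori. The exterior of this link is the exterior of the five tori.

Take a collar $T\times[0,1]\times S^1$ of the boundary component $T\times 0\times S^1$ of this exterior.
Choose an arc $\gamma$ in $T\times[0,1]$, with a neighborhood $\gamma\times D^2$ whose ends are
$D_1\times 0$ and $D_2\times 0$, such that the exterior $Q$ of $\gamma$ has incompressible boundary.
Add the annulus $\gamma\times S^1$ to the link. The new exterior $\Omega$ is the union of $Q\times S^1$
and a copy of the exterior of the five tori, glued along a 3-torus.
Thus $\partial\Omega$ is incompressible by (W). The other conditions for tightness hold because
$P$, $G$, and the annulus have incompressible boundary.
\end{proof}

\begin{lemma}\label{double}
Let $B$ be a tight link in a $k$-ball $F$. Then the double of $B$, in the double of $F$, is the boundary of
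a tight link $B'$ in the $(k+1)$-ball. The boundary of each component of $B'$ is either empty or
the double of one component of $B$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be as above, and put $C=\partial B$. Let $D'$ be a disk with $D\subset\inter D'$ and
$\partial D'=\alpha\cup\beta$, and put $P'=D'-\inter(D_1\cup D_2)$. The manifold
$$U=(F\times\alpha)\cup_{\partial F\times\alpha}(\partial F\times D')$$
is a $(k+1)$-ball containing the link $(B\times\alpha)\cup(C\times D')$.
Using a collar of $\partial F$ in which $B\times D^2$ is a product, we identify $\partial U$, with its link,
with the double of $F$, with its link. The boundary link and its exterior are
$$2B=(B\times\partial\alpha)\cup(C\times\beta)\quad\hbox{and}\quad
2X=(X\times\partial\alpha)\cup(Y\times\beta).$$

Remove $Y\times\inter(D_1\cup D_2)$ from the exterior of the link in $U$. This leaves
$$X_1=(X\times\alpha)\cup_{Y\times\alpha}(Y\times P').$$
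Put $B_1=(B\times\alpha)\cup(C\times P')$. Then $\partial X_1$ is the union of
$$\Phi_0=2X\sqcup(Y\times\partial D_1)\sqcup(Y\times\partial D_2)\quad\hbox{and}\quad
\Phi_1=B_1\times S^1,$$
which meet in $\Gamma=\partial B_1\times S^1$.
We claim that $X_1$ has incompressible faces with corner $\Gamma$.

By Lemma \ref{amalgam}, applied to $B\times\alpha$ and $C\times P'$, both $2B$ and $C\times P'$ are
incompressible in $B_1$. Hence $\Gamma$ is incompressible in $\Phi_1$.
By Lemma \ref{blocks}, with blocks $C\times S^1$, $Y$, two copies of $B\times S^1$, and two copies of $X$,
the set $2B\times S^1$ is incompressible in $2X$. As $C\times S^1$ is incompressible in $Y$, it follows that
$\Gamma$ is incompressible in $\Phi_0$.
By Lemma \ref{amalgam}, applied to $X\times\alpha$ and $Y\times P'$, the face $\Phi_0$ is incompressible in $X_1$.

For the other face, put $\Psi=(\partial X\times\alpha)\cup(Y\times P')$.
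This is the union of $\Phi_1$ and $Y\times P'$ along $C\times S^1\times P'$, so $\Phi_1$ is incompressible
in $\Psi$ by (W). It is also the union of $\partial X\times\alpha$ and $Y\times P'$ along $Y\times\alpha$,
so $\partial X\times\alpha$ is incompressible in $\Psi$.
Finally, $X_1$ is the union of $\Psi$ and $X\times\alpha$ along $\partial X\times\alpha$,
so $\Psi$ is incompressible in $X_1$. This proves the claim.

Drill a copy of $\Gamma$ out of the interior of $X_1$. By Lemma \ref{corner}(a), the result $X_2$ has
incompressible boundary.

The part of $U$ that we have removed is not yet a link, because $Y\times D_1$ and $Y\times D_2$ end on
the region $C\times D\times D^2$. Inside this region, put the product of $C$ with the link of
Lemma \ref{fourball}. We obtain a link $B'$ in $U$ consisting of
$$(B\times\alpha)\cup\big(C\times(D'-\inter D)\big)\cup(C\times G)$$
and the following closed manifolds: the two copies of $Y$ joined by $C\times\gamma\times S^1$, the copy of
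$\Gamma$, and the products of $C$ with four tori. The assertion about components is now clear.
The exterior of $B'$ is
$$X'=X_2\cup_{C\times P\times S^1}(C\times\Omega).$$

To prove tightness, take as blocks first $2B\times S^1$ and $C\times\partial P\times S^1$, then the pieces
into which these cut $\partial X_2\cup(C\times\partial\Omega)$, and last $X_2$ and $C\times\Omega$.
Apart from closed aspherical manifolds, the pieces are
$$2X,\quad Y\times\partial D_i,\quad C\times P\times S^1,\quad C\times G\times S^1,\quad
C\times\gamma\times S^1\times S^1,$$
and
$$\Big((B\times\alpha)\cup\big(C\times(D'-\inter D)\big)\Big)\times S^1.$$
Each has incompressible boundary, the last one by Lemma \ref{amalgam}.
The sets $2B\times S^1$, $2X$, $B'\times S^1$, and $\partial X'$ are unions of blocks.
Hence $B'$ is tight by Lemma \ref{blocks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{link}]
Let $\sigma$ be a simplex with ordered vertices $v_0,\ldots,v_k$, $k\geq 1$, and barycentric coordinates
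$\lambda_0,\ldots,\lambda_k$. Let $\rho$ be the reflection of $\sigma$ that exchanges $v_0$ and $v_1$. Put
$$\sigma^+=\{\lambda_0\geq\lambda_1\},\quad \sigma^0=\{\lambda_0=\lambda_1\},\quad
\sigma^-=\{\lambda_0\leq\lambda_1\}.$$
The {\it cells} of a simplicial complex with ordered vertices are its vertices and all the sets
$\sigma^+,\sigma^0,\sigma^-$. If a face of $\sigma$ contains $v_0$ and $v_1$, then they are its first two
vertices. It follows that the boundary of each cell is a union of cells, and that
$F=\sigma^+\cap\partial\sigma$ is a $(k-1)$-ball, made of cells, with $\partial F=\partial\sigma^0$.

Suppose that each cell $c$ carries a tight link $B_c$, with exterior $X_c$, and that the link in $c$
restricts to the given link in each cell of $\partial c$. Then the sets $B_c\times S^1$ and $X_c$, ordered by
the dimension of $c$, are blocks as in Lemma \ref{blocks}. In a union of cells that is a manifold, the union of
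the sets $B_c\times\inter D^2$ is open, and so the $B_c$ form a link. This link is tight by Lemma \ref{blocks}.

By induction on $k$, we construct a link in the ordered $k$-simplex, and label each of its components by a vertex,
so that the following conditions hold.
\begin{enumerate}
\item The link restricts to a tight link in each cell. On each proper face it restricts to the labelled link
already constructed for an ordered simplex of that dimension.
\item The link, its product structure, and its labels are invariant under $\rho$.
\item All labels are among $v_2,\ldots,v_k$.
\end{enumerate}
For $k\leq 1$ take the empty link. For $k\geq 2$, condition 1 defines a labelled link in $\partial\sigma$.
It is invariant under $\rho$. Indeed, on a face containing $v_0$ and $v_1$ this is condition 2 for that face.
On any other face, $\rho$ preserves the order of the vertices, and it fixes the labels by condition 3.

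The link in $F$ is tight. Copy it, with its labels, to $\sigma^0$ by a homeomorphism that fixes $\partial F$.
Then $\partial\sigma^+=F\cup\sigma^0$ carries the double of a tight link.
By Lemma \ref{double} and coning, this double extends to a tight link in $\sigma^+$.
A component with boundary inherits a label, and we label the closed components by $v_k$.
Reflecting $\sigma^+$ to $\sigma^-$ completes the induction.

Now triangulate $W$, and form a complex $\hat W$ by attaching a cone to each boundary component.
Order the vertices with the cone points first, and put the link just constructed in each simplex.
The union is a link $B\times D^2$ that misses the vertices, with $B$ closed.
By condition 1, each component has a single label $v$ and lies in the open star of $v$.
By condition 3, $v$ is not a cone point, and so this open star is a copy of $\realnos^n$.

Remove a small open conical neighborhood of each cone point $w$. What remains is a copy of $W$, with one
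boundary component $\Lambda_w$ for each $w$. There is a homeomorphism from $\hat W$ minus the cone points onto the
interior of this copy that fixes the link. Hence each component of the link lies in a copy of $\realnos^n$ in $W$.

It remains to check tightness. Replace the block $w$ by $\Lambda_w$. For each other cell $c$ containing $w$,
let $X_c^t$ be the truncation of $X_c$, and replace the block $X_c$ by $X_c^t\cup\Lambda_w$.
This block meets the earlier ones in $\partial X_c^t\cup\Lambda_w$.
Now $X_c^t$ is homeomorphic to $X_c$, and it meets $\Lambda_w$ in a simplex lying in $\partial X_c^t$.
So the pair $(X_c^t\cup\Lambda_w,\ \partial X_c^t\cup\Lambda_w)$ is homotopy equivalent to
$(X_c\vee\Lambda_w,\ \partial X_c\vee\Lambda_w)$.
As $\Lambda_w$ is aspherical, Lemma \ref{blocks} still applies.
Therefore $\partial W\sqcup(B\times S^1)$ is incompressible in the exterior of the link.
\end{proof}

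\section{Surgery on the link in odd dimensions}

\begin{lemma}\label{product}
Let $C$ be a closed manifold such that $C\times D^2$ is realizable. Then $C\times W$ is realizable for every
manifold $W$ with aspherical boundary.
\end{lemma}

\begin{proof}
Let $C\times D^2\sim E$ with $\partial E=C\times S^1$ incompressible, and write $W=X\cup(B\times D^2)$ as in
Theorem \ref{link}. Then $C\times W\sim(C\times X)\cup(E\times B)$, and the boundary of this manifold is
incompressible by (W).
\end{proof}

Let $H$ be an orientable 3-dimensional handlebody of positive genus, and let $\psi$ be an orientation preserving
homeomorphism of $H$ that is the identity on a disk $D^2\subset\partial H$.
The mapping torus $R$ of $\psi$ fibers over $S^1$, and
$$\partial R=K\cup(S^1\times D^2).$$
Here $K$ fibers over $S^1$ with fiber a once-punctured surface of positive genus, so $\partial K$ is
incompressible in $K$. The groups $H_1(H)$ of the fibers of $R$ form a local system $V$ on $S^1$.

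As in Cappell and Shaneson \cite{CS}, we choose the monodromy so that a Wang sequence forces homology to vanish.

\begin{lemma}\label{twist}
Let $M_f\to S^1$ be the mapping torus of a homeomorphism $f$ of a compact polyhedron $P$.
Then $H$ and $\psi$ can be chosen so that $H_*(M_f;V)=0$, where $V$ is pulled back from $S^1$.
\end{lemma}

\begin{proof}
As $H_*(P)$ is finitely generated, there is a monic integer polynomial $q$ of positive degree with $q(f_*)=0$.
The ring $\integers[t]/(tq(t)+1)$ is a free abelian group of finite rank $g$, and $t$ and $q(t)$ are units in it.
Identify it with $H_1(H)$ for $H$ of genus $g$.
Sliding, exchanging, and reversing handles away from $D^2$ realizes all of ${\rm GL}_g(\integers)$.
So we may take $\psi_*=t^{\pm1}$, with the sign chosen so that the Wang homomorphism of $M_f$ is
$t^{-1}f_*-1$ acting on $H_*(P)\otimes H_1(H)$.
The commuting operators $t$ and $f_*$ satisfy
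$$q(t)=q(t)-q(f_*)=(t-f_*)\,s(t,f_*)$$
for an integer polynomial $s$. Hence $t-f_*$ is invertible, and so is the Wang homomorphism.
\end{proof}

Take $P$ to be a point, and call the resulting manifolds $R_0$ and $K_0$. Then
$H_*(R_0,S^1\times D^2)=H_{*-1}(S^1;V)=0$, and so
\begin{equation}\label{knot}
S^1\times D^2\sim K_0,\quad\hbox{with $\partial K_0$ incompressible in $K_0$.}
\end{equation}
By Lemma \ref{product}, $S^1\times W$ is realizable whenever $\partial W$ is aspherical.
Replacing a product with $S^1\times D^2$ by a product with $K_0$ is a form of the knot surgery of
Fintushel and Stern \cite{FS}.

Every closed orientable smooth manifold $B$ of odd dimension $m\geq 3$ has an open book decomposition, by
Alexander \cite{Alexander} for $m=3$, Lawson \cite{Lawson} for $m\geq 7$, and Quinn \cite{Quinn} for $m=5$.
This means that $B=M_f\cup(J\times D^2)$, where $J$ is a closed $(m-2)$-manifold, and $M_f$ is a mapping torus
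whose fibration restricts to the projection $J\times S^1\to S^1$ on its boundary.

\begin{lemma}\label{hole}
Let $m\geq 3$ be odd, and assume Theorem \ref{odd} in dimensions $m$ and $m-2$.
If $B$ is a closed, orientable, smoothable, aspherical $m$-manifold, then $B\times D^2$ is realizable.
\end{lemma}

\begin{proof}
Two disks occur. Write $D_a$ for the disk normal to the binding and $D_b$ for the second factor of $B\times D^2$,
and let $S_a$ and $S_b$ be their boundaries.
If $Z$ is a homology cobordism between closed orientable manifolds $N$ and $N'$, then the manifold $Z\times D^2$
shows that
\begin{equation}\label{collar}
N\times D^2\sim(Z\times S^1)\cup(N'\times D^2).
\end{equation}

{\it Step 1. Making the two parts of the open book aspherical.}
Write $B=M_f\cup(J\times D_a)$, and choose $H$ and $\psi$ by Lemma \ref{twist}.
By Theorem \ref{odd}, there is a homology cobordism $Z_1$ from $J$ to a closed aspherical manifold $C$.
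Put $M^+=M_f\cup(Z_1\times S_a)$, and extend the map $M_f\to S^1$ over $M^+$ by projection to $S_a$.
As $H_*(Z_1,J)=0$, the K\"unneth formula gives $H_*(M^+;V)=H_*(M_f;V)=0$.

The boundary $C\times S_a$ of $M^+$ is aspherical. So Theorem \ref{odd} gives a manifold $X\sim M^+$ with
incompressible boundary, and a map $X\to M^+$. The composite $\theta:X\to S^1$ is the projection on
$\partial X=C\times S_a$, and
$$H_*(X;\theta^*V)=0.$$
By (\ref{collar}), there is a homology cobordism $Z$ from $B$ to $B'=X\cup(C\times D_a)$, and
$$B\times D_b\sim(Z\times S_b)\cup(X\times D_b)\cup(C\times D_a\times D_b).$$

{\it Step 2. Twisting over $X$.}
Identify $D_b$ with the fixed disk in $\partial H$, and pull back the bundles $R$ and $K$ by $\theta$.
Then $\theta^*R$ is a manifold with boundary
$$(X\times D_b)\cup\theta^*K\cup(C\times R).$$
The homology of the pair $(H,D_b)$ is concentrated in degree one. Hence the Serre spectral sequence gives
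$$H_*(\theta^*R,\,X\times D_b)=H_{*-1}(X;\theta^*V)=0.$$
Therefore $X\times D_b\sim\theta^*K\cup(C\times R)$. Let $A_0$ be the 4-manifold obtained by gluing $R$ to
$D_a\times D_b$ along $S_a\times D_b$. Then $\partial A_0=K\cup(D_a\times S_b)$, and
$$B\times D_b\sim(Z\times S_b)\cup\theta^*K\cup(C\times A_0).$$

{\it Step 3. Moving a face.}
The first and third of these pieces meet along $C\times D_a\times S_b$, whose boundary is compressible.
We remedy this without changing their union.
Let $H'\subset D_a\times[0,1)$ be the solid torus obtained by attaching a 1-handle to the top of
$D_a\times[0,1/2]$, and let $G$ be the punctured torus $\partial H'-\inter(D_a\times 0)$.
Regard $C\times H'$ as lying in a collar of $B'$ in $Z$, and let $Z'$ be the closure of its complement. Put
$A_1=A_0\cup(H'\times S_b)$. Then
$$\partial Z'=B\sqcup\big(X\cup(C\times G)\big)\quad\hbox{and}\quad\partial A_1=K\cup(G\times S_b),$$
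and both are aspherical by (W). We now have $B\times D_b\sim U_1\cup U_2\cup U_3$, where
$$U_1=Z'\times S_b,\quad U_2=\theta^*K,\quad U_3=C\times A_1.$$
These pieces meet in pairs along the three faces
$$X\times S_b,\quad C\times K,\quad C\times G\times S_b.$$
The faces have the common boundary $\Gamma=C\times S_a\times S_b$, which is incompressible in each of them.

{\it Step 4. Realizing the pieces.}
The piece $U_1$ is realizable by (\ref{knot}) and Lemma \ref{product}.
The manifold $C\times D^2$ has dimension $m$ and aspherical boundary, so it is realizable by Theorem \ref{odd}.
Hence $U_3$ is realizable by Lemma \ref{product}.

The piece $U_2$ is a bundle over the aspherical manifold $X$ whose fiber is a surface with incompressible boundary.
By the homotopy sequence of the bundle, its faces $X\times S_b$ and $C\times K$ are incompressible.
Moreover, $\Gamma\times D^2\sim C\times S^1\times K_0$ is realizable.
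Hence $U_2$ is realizable by Lemma \ref{corner}(b).

Replace each $U_i$ by a manifold $U_i'\sim U_i$ with incompressible boundary.
Apply Lemma \ref{blocks}, taking as blocks $\Gamma$, the three faces, $B\times S_b$, and $U_1',U_2',U_3'$.
We conclude that $B\times S_b$ is incompressible in $U_1'\cup U_2'\cup U_3'\sim B\times D_b$.
\end{proof}

We use two facts from smoothing theory \cite{HM}. A PL manifold $B$ is smoothable if $B\times\realnos^2$ is.
A smoothing of a neighborhood of a subpolyhedron $N$ of a PL manifold $Z$ extends over $Z$ if the groups
$H^{i+1}(Z,N;\pi_i(PL/O))$ vanish.

\begin{proof}[Proof of Theorem \ref{odd}]
We induct on the odd number $n=\dim W$. For $n=1$ take $W'=W$.
For $n\geq 3$, write $W=X\cup(B\times D^2)$ as in Theorem \ref{link}. Then $B$ is closed and aspherical.
Each component of $B\times\inter D^2$ is an open subset of $\realnos^n$, so $B$ is orientable and smoothable.

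By (\ref{knot}) when $n=3$, and by Lemma \ref{hole} when $n\geq 5$, each component $N$ of $B\times D^2$ has a
homology cobordism $Z_N$ to a manifold $N'$ with incompressible boundary.
Let $W'$ be the union of $X$ and the manifolds $N'$. Then $W\sim W'$, and $\partial W'$ is incompressible by (W).

Each $N$ lies in a contractible open set $O_N\subset W$, so its inclusion extends to a map $Z_N\to O_N$.
These maps define a retraction onto $W$ of the polyhedron $Z^*=X\cup\bigcup_N Z_N$, which contains both $W$ and $W'$.
Let $r$ be its restriction to $W'$.
A local system $L$ on $W$ is constant on $O_N$, so its pull back is constant on $Z_N$.
By excision, the homology of $(Z^*,W)$ and of $(Z^*,W')$ with these coefficients is zero.
Hence $r_*$ is an isomorphism.

If $W$ is smooth, then its smoothing extends over the homology cobordism from $W$ to $W'$. So $W'$ is smoothable.
\end{proof}

\section{Construction of the homology spheres}

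Theorem \ref{odd} supplies homology spheres of odd dimension. To reach the dimensions divisible by four, we need one
more building block.

\begin{lemma}\label{acyclic}
There is an acyclic 4-manifold $A$ with incompressible boundary.
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be pairs of pants, with boundary circles $c_0,c_1,c_2$ and $d_0,d_1,d_2$.
The boundary of $P\times P'$ consists of the six pieces $c_i\times P'$ and $P\times d_j$, which meet along the nine tori
$c_i\times d_j$. The group $H_1(P\times P')$ has the basis $c_1,c_2,d_1,d_2$.

By (\ref{knot}), the map $H_1(\partial K_0)\to H_1(K_0)$ is onto, and its kernel is generated by a circle $\mu$.
Attach four copies of $K_0\times[0,1]$, along $\partial K_0\times[0,1]$, to neighborhoods in $\partial(P\times P')$ of the tori
$$c_1\times d_1,\quad c_1\times d_2,\quad c_2\times d_2,\quad c_2\times d_1,$$
sending $\mu$ to $c_1$, $d_2$, $c_2$, $d_1$, respectively. Call the result $X$.
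Then $H_1(X)=0$ by the Mayer-Vietoris sequence, and $\chi(X)=\chi(P)\chi(P')=1$.
The five unused tori join the six pieces in the pattern of a tree, so $\partial X$ is connected.
By duality, $H_3(X)=H^1(X,\partial X)=0$ and $H^3(X)=H_1(X,\partial X)=0$.
Thus $H_2(X)$ is torsion free, and it has rank zero because $\chi(X)=1$. So $X$ is acyclic.

Thirteen tori cut $\partial X$ into the six pieces and eight copies of $K_0$, again in the pattern of a tree.
Each of these has incompressible boundary, and is incompressible in $X$ by (W).
Coloring the tree with two colors, we see that $X$ has incompressible faces, with a union of tori as corner.
Since $T^2\times D^2\sim S^1\times K_0$, Lemma \ref{corner}(b) gives $X\sim A$ with $\partial A$ incompressible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
The case $n=3$ is classical, and the case $n=4$ is the theorem of Ratcliffe and Tschantz \cite{RT}. Let $n\geq 5$.
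Let $\pi$ be a finitely presented group with $H_1(\pi)=H_2(\pi)=0$. By Kervaire \cite{Kervaire}, for every $m\geq 5$
there is a smooth homology $m$-sphere $\Sigma^m_\pi$ with fundamental group $\pi$.
We construct a smooth aspherical homology $n$-sphere whose fundamental group maps onto $\pi$.
Note that the map $r$ of Theorem \ref{odd} is onto on $\pi_1$, as one sees from $H_0$ with group ring coefficients.

If $n$ is odd, apply Theorem \ref{odd} to $\Sigma^n_\pi$.

For $n$ divisible by four, we construct acyclic manifolds $A^1,A^5,A^9,\ldots$, of the indicated dimensions, with
incompressible boundary. Let $A^1$ be an interval. Given $A^{4k-3}$, the product $A\times A^{4k-3}$ is acyclic.
Hence it is smoothable, and its boundary
$$\Sigma^{4k}=(\partial A\times A^{4k-3})\cup(A\times\partial A^{4k-3})$$
is a smooth homology $4k$-sphere. The intersection $\partial A\times\partial A^{4k-3}$ is incompressible in both parts,
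so $\Sigma^{4k}$ is aspherical by (W). We may therefore apply Theorem \ref{odd} to the connected sum
$(A\times A^{4k-3})\,\#\,\Sigma^{4k+1}_\pi$. The result is an acyclic manifold $A^{4k+1}$ with incompressible boundary,
whose fundamental group maps onto $\pi$.
For $k\geq 2$, the projection $\Sigma^{4k}\to A^{4k-3}$ has a section, so $\pi_1(\Sigma^{4k})$ maps onto $\pi$.

Finally, let $\pi$ be the free product of $j$ copies of the binary icosahedral group. By Grushko's theorem, a group that
maps onto $\pi$ needs at least $j$ generators. As $j$ is arbitrary, infinitely many fundamental groups occur in each dimension.
\end{proof}

\section{Properties of the examples}

The proof of Theorem \ref{spheres} shows that if $n\geq 5$ and $n\not\equiv 2\pmod 4$, then every finitely presented group
$\pi$ with $H_1(\pi)=H_2(\pi)=0$ is a quotient of the fundamental group of an aspherical homology $n$-sphere.

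The map $r$ of Theorem \ref{odd} is acyclic, like the map of Kan and Thurston. Thus every closed connected PL manifold $M$
of odd dimension, orientable or not, is homotopy equivalent to the plus construction on a closed aspherical manifold $M'$,
with respect to a perfect normal subgroup. Each covering space of $M$ has the homology of the induced covering space of $M'$.

In every even dimension $2k$ there is a closed manifold with $(-1)^k\chi<0$. One may take $S^{2k}$ when $k$ is odd, and the
connected sum of two copies of $S^1\times S^{2k-1}$ when $k$ is even. Hence Theorem \ref{odd} fails in each even dimension in
which the Hopf-Thurston conjecture holds. In dimension four this conjecture follows from the Singer conjecture, a proof of
which has been announced in \cite{Singer}. Nothing above depends on that announcement.

The homology 4-spheres of Ratcliffe and Tschantz have Riemannian metrics of nonpositive curvature. Our proof of asphericity
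is topological, and we do not know whether the examples of higher dimension can be chosen to have such metrics.

\end{document}
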